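\documentclass[11pt]{amsart}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{coralph}[theoalph]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\Gamma_\infty}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
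\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Exp}{Exp}

\title[Periodic data rigidity of expanding maps]{De la Llave examples are the only obstruction to periodic data rigidity of expanding maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the periodic data rigidity problem for $C^\infty$ expanding maps in all dimensions. Up to a finite cover, two conjugate expanding maps have the same periodic eigenvalues if and only if both arise from one expanding map by iterating de la Llave's skew product construction. In particular, every expanding map of a torus in an irreducible homotopy class is determined by its periodic eigenvalues up to $C^\infty$ conjugacy. We assume no genericity, bunching, domination or closeness to a linear map.
\end{abstract}

\maketitle

\section{Introduction}

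This paper classifies the smooth expanding maps which share their periodic data. A $C^\infty$ map $f$ of a closed connected manifold $M$ is \emph{expanding} if $Df$ lengthens every nonzero vector for some Riemannian metric. These are the uniformly hyperbolic systems without a stable direction. By work of Shub and Gromov~\cite{Sh,Gr}, each of them lifts to a finite cover on which it is topologically conjugate to an endomorphism of a nilmanifold.

Let $h\circ f=g\circ h$ be a topological conjugacy between two expanding maps. We call $f$ and $g$ \emph{isospectral} if $Df^n(p)$ and $Dg^n(h(p))$ have the same characteristic polynomial whenever $p=f^n(p)$. This is necessary for $h$ to be a diffeomorphism. In dimension one it is sufficient.

\begin{theorem}[Shub--Sullivan~\cite{SS}]
The conjugacy between two isospectral $C^\infty$ expanding maps of the circle is a $C^\infty$ diffeomorphism.
\end{theorem}

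The analogue for Anosov diffeomorphisms of $\T^2$ is due to de la Llave, Marco and Moriy\'on~\cite{MM,dlL}.

\begin{definition}
An expanding map $f$ is \emph{rigid} if, for every expanding map $g$ which is isospectral to $f$, the conjugacy $h$ is a $C^\infty$ diffeomorphism.
\end{definition}

\subsection{De la Llave examples and torus extensions}

De la Llave~\cite{dlL} discovered that rigidity can fail in higher dimension. The expanding version of his example is the pair
$$
(x,y)\mapsto(3x,2y),\qquad (x,y)\mapsto(3x,2y+\cos2\pi x),\qquad (x,y)\in\T^2 .
$$
These maps are isospectral, but the conjugacy shears the second coordinate by the nowhere differentiable function $-\sum_{n\ge0}2^{-n-1}\cos(2\pi3^nx)$. The construction works in the following generality.

\begin{definition}
An expanding map $f\colon M\to M$ is a \emph{torus extension} of an expanding map $\bar f\colon\bar M\to\bar M$ if there are a torus $T$ of positive dimension, an endomorphism $B$ of $T$ and a smooth principal $T$-bundle $\pi\colon M\to\bar M$ such that
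$$
\pi\circ f=\bar f\circ\pi,\qquad f(t\cdot x)=B(t)\cdot f(x).
$$
The base may be a point. An \emph{iterated torus extension} is obtained by taking a finite number, possibly zero, of successive torus extensions.
\end{definition}

\begin{lemma}\label{lem_dll}
A torus extension over a base of positive dimension is not rigid.
\end{lemma}

\begin{proof}
For a small smooth $\varphi\colon\bar M\to\mathrm{Lie}(T)$, put $g(x)=\exp\varphi(\pi x)\cdot f(x)$. This is a torus extension of $\bar f$ with the same $B$. It is isospectral to $f$ via $h(x)=\exp\psi(\pi x)\cdot x$, where $\psi=-\sum_{n\ge0}B^{-n-1}\varphi\circ\bar f^n$ solves
$$
\psi\circ\bar f-B\psi=\varphi .
$$
Choose a fixed point $p$ of $\bar f$, a preimage $q\ne p$ of $p$, and a backward orbit of $q$ converging to $p$. Let $\varphi$ be supported in a small neighborhood $O$ of $q$. Then $\psi=B^n\psi\circ\bar f^{-n}$ on $O$ and on $\bar f(O)$, for inverse branches $\bar f^{-n}$ which converge exponentially to $p$. Hence there is $r$, independent of $\varphi$, with the following property: if $\psi$ is smooth and has zero $r$-jet at $p$, then $\psi=0$ on $O\cup\bar f(O)$, and so $\varphi=0$. Thus $\psi$ is smooth only for $\varphi$ in a finite-dimensional space.
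\end{proof}

The natural question is whether this is the only way in which rigidity fails. For Anosov diffeomorphisms, Gogolev~\cite{Go} showed that de la Llave's examples account for all isospectral perturbations of the product automorphism of $\T^4$. Gogolev and Leguil~\cite{GL} proved local and deformation rigidity of generic diffeomorphisms near these examples. They asked for global and volume-preserving versions, and proposed a conjecture aimed at describing all the exceptions. Much is also known when one of the two diffeomorphisms is an irreducible automorphism~\cite{GKS,DG,KS26}; that line of work culminates in Wang's global theorem~\cite{W} and the bootstrap theorem of~\cite{KSW}. For nonlinear pairs on $\T^3$, see~\cite{MP}.

The closest earlier work is that of Gogolev and Rodriguez Hertz~\cite{GRH}. They showed that expanding maps with the same periodic Jacobians fiber over smoothly conjugate maps, with the Jacobians coming from the base. They deduced rigidity on an open and dense set, and for irreducible toral maps whose measure of maximal entropy is singular. Their theorem does not describe the dynamics in the fibers. In particular it gives no information when the Jacobian is constant, as it is for a linear map composed with a volume-preserving diffeomorphism.

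\subsection{Classification and rigidity}

We answer the question completely for expanding maps. In Theorems~\ref{thmA} and~\ref{thmB} the fundamental group is nilpotent. As recalled above, this can always be arranged by lifting to a finite cover.

\begin{theoalph}\label{thmA}
Let $f$ and $g$ be $C^\infty$ expanding maps of closed manifolds with nilpotent fundamental group, conjugate via a homeomorphism $h$. Then $f$ and $g$ are isospectral if and only if they are iterated torus extensions of expanding maps $\bar f$ and $\bar g$ such that $h$ descends to a $C^\infty$ diffeomorphism conjugating $\bar f$ to $\bar g$.
\end{theoalph}

\begin{theoalph}\label{thmB}
A $C^\infty$ expanding map of a closed manifold with nilpotent fundamental group is rigid if and only if it is not a torus extension over a base of positive dimension.
\end{theoalph}

\begin{coralph}\label{corC}
A $C^\infty$ expanding map $f$ of a closed manifold $M$ is rigid in each of the following cases:
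\begin{enumerate}
\item $M$ is homeomorphic to a torus, and the characteristic polynomial of $f_*$ on $H_1(M,\mathbb Q)$ is irreducible over $\mathbb Q$;
\item there is a point $p=f^n(p)$ such that no eigenvalue of $Df^n(p)$ is an algebraic integer.
\end{enumerate}
\end{coralph}

\begin{remark}
The intermediate stages of the two towers in Theorem~\ref{thmA} need not correspond under $h$. For instance, the maps $(3x,2y+\varphi_1(x))$ and $(3x+\varphi_2(y),2y)$ are isospectral.
\end{remark}

\begin{remark}
We do not prove the corresponding classification for Anosov diffeomorphisms, which are the subject of~\cite{GL}. Our argument rests on a dense group of \emph{smooth} symmetries, built from inverse branches. For an Anosov diffeomorphism its place is taken by the stable holonomies, which in general are only H\"older.
\end{remark}

Two questions remain.
\begin{enumerate}[label=\textbf{(Q\arabic*)}]
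\item \emph{Invertible version.} Does Theorem~\ref{thmA} hold for Anosov diffeomorphisms of nilmanifolds?
\item \emph{Finite regularity.} Does a version of it hold for $C^r$ expanding maps, with $r$ independent of the maps?
\end{enumerate}

The proof of Theorem~\ref{thmA} has five steps.
\begin{enumerate}
\item The functions which $h$ keeps smooth define a foliation $V$, and $h$ is smooth transversely to it. Such matching functions, and the use of deck transformations to straighten their level sets, come from~\cite{GRH}.
\item We compute the leading term of the trace of the derivative along periodic orbits which shadow several homoclinic excursions. This is a noncommutative counterpart of the period expansions of~\cite{GL,GLRH}. It pairs an irreducible factor of $Df$ with one of $Dg$.
\item Each factor carries a canonical space of sections, and we show that this space is finite-dimensional on every leaf of $V$. This is the central step. The chains used in it resemble the Segre sets of CR geometry~\cite{BER}.
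\item We deduce that the two factors are flat along $V$ and isomorphic. We can then cancel them and repeat, until all factors are exhausted.
\item Flatness produces a smooth flow which is a translation in the algebraic model. Ergodic theory promotes it to a smooth torus action. Here we use polynomial functions in the sense of non-stationary normal forms~\cite{GK,KS17,Me}; see~\cite{KS25} for a related use of normal forms. We divide by the torus and continue.
\end{enumerate}

\section{Preparations and plan of the proof}

\subsection{The algebraic model}

Let $f$, $g$ and $h$ be as in Theorem~\ref{thmA}. By~\cite{Sh}, there are a simply connected nilpotent Lie group $N$, a lattice $\Gamma$ and an automorphism $L$ with $L(\Gamma)\subset\Gamma$ such that $f$ is topologically conjugate to the map induced by $L$ on $\Gamma\backslash N$. All eigenvalues of $L$ on the Lie algebra $\mathfrak n$ have modulus greater than one. We write $o$ for the identity of $N$. Connected Lie subgroups of $N$ are closed, and we call one \emph{rational} if it meets $\Gamma$ in a lattice.

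A smooth structure $\cM$ on the topological space $N$ is \emph{admissible} if the left translations by $\Gamma$ are smooth and $L$ induces a smooth expanding map of $\Gamma\backslash\cM$. After identifying both manifolds with $\Gamma\backslash N$, the conjugacy $h$ becomes the identity, and $f$, $g$ become two admissible structures $\cM$, $\cM'$. The Lie group structure is admissible as well. Since conjugacies between expanding maps are bi-H\"older, right translations are locally H\"older in every admissible structure.

Fix a $\Gamma$-invariant metric on $\cM$ with $\|DL^{-1}\|\le\kappa<1$. By the chain rule, all covariant derivatives of $DL^{-n}$ are $O(\kappa^n)$, uniformly on $\cM$. Together with Taylor's formula this gives the following estimate. If $k>r$ and a function $\psi$ has zero $r$-jet at $L^{-n}x$, then
\begin{equation}\label{eq_flat}
\|\psi\circ L^{-n}\|_{C^k(B(x,R))}\le c(k,R)\,\kappa^{(r+1)n}\|\psi\|_{C^k(B(L^{-n}x,R))}.
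\end{equation}

The subgroup $\G=\bigcup_{n\ge0}L^{-n}(\Gamma)$ is dense in $N$. It acts by left translations, and this action is smooth in every admissible structure. Let $\cG$ be the group generated by $\G$ and $L$. Because all orbits of $\G$ are dense, we have the following principle, which we use constantly.
\begin{enumerate}[label=\textbf{(H)},ref=(H)]
\item\label{H} A semicontinuous $\G$-invariant function $N\to\mathbb Z$ is constant. The same holds for $\G\times\G$ acting on $N\times N$.
\end{enumerate}

\subsection{Matching functions}

A function on an open subset of $N$ is \emph{matching} if it is smooth for both $\cM$ and $\cM'$. A connected $L$-invariant Lie subgroup $K$ is \emph{regular} for $\cM$ if $N/K$ has a smooth structure which makes $\cM\to N/K$ a submersion. In that case we denote by $V$ the foliation by the cosets $xK$.

\begin{lemma}\label{lem_K}
There is a subgroup $K$ which is regular for both $\cM$ and $\cM'$, and such that the two smooth structures on $N/K$ coincide. Every matching function is locally constant on the cosets $xK$.
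\end{lemma}

\begin{proof}
By~\ref{H}, the $\cM$-differentials of matching functions span a space of constant dimension $q$. Near any point choose matching functions $\phi=(\phi_1,\dots,\phi_q)$ with independent differentials. Their level sets are the plaques of a smooth foliation $V$ of $\cM$, and every matching function is locally a smooth function of $\phi$. The same construction in $\cM'$ gives a map $\phi'$. Each of the open maps $\phi$, $\phi'$ is a smooth function of the other, so they differ by a local diffeomorphism. Hence $V$ is also a smooth foliation of $\cM'$, with the same transverse charts.

A path lies in a leaf if and only if all matching functions are locally constant along it. So, given a path $c$ starting at $o$, the set of $x$ for which $xc$ lies in a leaf is closed. This set is $\G$-invariant, hence it is empty or equal to $N$. Therefore the leaves are the sets $xK$, where $K$ is the leaf through $o$. It follows that $K$ is a path connected $L$-invariant subgroup, and it is a Lie subgroup by Yamabe's theorem~\cite{Y}. The maps $\phi$ descend to charts on $N/K$.
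\end{proof}

\subsection{Cocycles and slow projections}

A \emph{cocycle} over $\cM$ is a smooth real vector bundle $E\to\cM$ with an action of $\cG$ by smooth bundle maps which covers the action on $N$. The main example is $T\cM$. A \emph{subcocycle} is a smooth invariant subbundle. A cocycle $E\ne0$ is \emph{irreducible} if its only subcocycles are $0$ and $E$. A \emph{factor} of $E$ is an irreducible subquotient. By~\ref{H}, the common kernel of a $\cG$-invariant space of smooth sections of $E^*$ is a subcocycle.

Let $a=\gamma L^{-n}$ with $\gamma\in\G$ and $n\ge1$. Conjugating by a power of $L$, we may assume that $\gamma\in\Gamma$. Then $a$ is a contraction which covers an inverse branch of $f^n$. So $a$ has a unique fixed point $x_a$, and we define the \emph{character} of $E$ by
$$
\chi_E(a)=\tr(a|E_{x_a}).
$$
If $f$ and $g$ are isospectral, then $\chi_{T\cM}=\chi_{T\cM'}$.

Let $\rho=\rho(E)$ be the spectral radius of $L^{-1}$ on $E_o$. Let $U=U(E)\subset E_o$ be the real spectral subspace of the eigenvalues of modulus $\rho$, and put $\Lambda=L^{-1}|_U$. As $N$ is contractible, we can trivialize $E$.

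\begin{lemma}\label{lem_slow}
There are $\theta<1$ and a smooth fiberwise linear map $\sigma\colon E\to U$ such that $\sigma|_U=\id$, $\sigma\circ L^{-1}=\Lambda\sigma$ and, locally uniformly in $x$,
\begin{equation}\label{eq_slow}
L^{-n}|_{E_x}=\Lambda^n\sigma_x+O\big((\theta\rho)^n\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $A_n(x)$ be the matrix of $L^{-n}|_{E_x}$, let $A=A_1(o)$, and let $\Pi$ be the spectral projection onto $U$. On compact sets, in any $C^k$ norm, $A_1\circ L^{-j}-A=O(\kappa^j)$. Hence, for every $\eps>0$,
\begin{equation}\label{eq_growth}
\|A_j\|_{C^k}=O\big((\rho e^\eps)^j\big).
\end{equation}
The identity
$$
A_n=A^n+\sum_{j<n}A^{n-1-j}(A_1\circ L^{-j}-A)A_j
$$
now shows that $\Lambda^{-n}\Pi A_n$ converges exponentially fast in every $C^k$ norm. It also shows that $(1-\Pi)A_n=O((\theta\rho)^n)$ for some $\theta<1$. We let $\sigma$ be the limit.
\end{proof}

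We call $\sigma$ the \emph{slow projection}. It is determined by~\eqref{eq_slow} and does not depend on the trivialization. For $\gamma\in\G$ put
$$
R_\gamma=\sigma\circ\gamma|_U\in\mathrm{End}(U).
$$
We regard $U$ as a module over the free algebra on the symbols $\Lambda$ and $R_\gamma$, $\gamma\in\G$. Let $\cF$ be the vector space of all functions $\G\to U$, and define
$$
\iota\colon E\to\cF,\qquad \iota(v)(\gamma)=\sigma(\gamma v).
$$
This map is equivariant for the action of $\cG$ on $\cF$ given by
$$
(\gamma_0\Phi)(\gamma)=\Phi(\gamma\gamma_0),\qquad (L\Phi)(\gamma)=\Lambda^{-1}\Phi(L^{-1}(\gamma)).
$$
Smoothness of maps into $\cF$ is understood coordinatewise.

\begin{lemma}\label{lem_irr}
Let $E$ be irreducible. Then:
\begin{enumerate}
\item $U$ is a simple module;
\item $\iota$ is injective on every fiber;
\item a smooth section of $E^*$ which vanishes on all vectors $\gamma u$, $\gamma\in\G$, $u\in U$, is zero.
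\end{enumerate}
\end{lemma}

\begin{proof}
Let $U_0\ne U$ be a submodule. The sections $\xi\circ\sigma\circ\gamma$, with $\xi\in U^*$ vanishing on $U_0$, span a nonzero $\cG$-invariant space. Their common kernel is a proper subcocycle, so it is zero. This kernel contains $U_0$, which gives (1). The case $U_0=0$ gives (2). The sections in (3) form a $\cG$-invariant space whose common kernel contains $U\neq0$, and hence equals $E$.
\end{proof}

\begin{definition}
An irreducible cocycle $E$ is \emph{flat along} a regular subgroup $K$ if $\iota(E_{xk})=\iota(E_x)$ for all $x\in N$ and $k\in K$.
\end{definition}

In this case the spaces $\iota(E_x)$ form a smooth bundle over $N/K$ whose pullback is $E$. Thus $E$ has a smooth $\cG$-invariant parallel transport along the leaves of $V$.

\subsection{Reduction to two propositions}

The following results are proved in Section~\ref{sec_proof}.

\begin{proposition}\label{prop_flat}
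Let $E$ and $E'$ be cocycles over $\cM$ and $\cM'$ with $\chi_E=\chi_{E'}$, and let $K$ be given by Lemma~\ref{lem_K}. Then every factor of $E$ is flat along $K$. If $\cM=\cM'$, then every factor of $E$ is smoothly isomorphic to a factor of $E'$.
\end{proposition}

\begin{proposition}\label{prop_torus}
Let $K\ne\{o\}$ be regular for an admissible structure $\cM$, and assume that every factor of $T\cM$ is flat along $K$. Let $N_*$ be the smallest rational normal subgroup containing $K$. Then there is a nontrivial rational $L$-invariant subgroup $C\subset N_*$, central in $N$, which acts smoothly on $\cM$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thmA} assuming Propositions~\ref{prop_flat} and~\ref{prop_torus}]
Assume that $f$ and $g$ are isospectral, and take $K$ from Lemma~\ref{lem_K}. If $K$ is trivial, then $\cM=\cM'$ and we are done. Otherwise the two propositions provide a subgroup $C$. The torus $C/(C\cap\Gamma)$ acts smoothly and freely on $\Gamma\backslash\cM$. So $f$ is a torus extension of the quotient map, which corresponds to an admissible structure $\bar\cM$ on $N/C$.

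We check that the hypotheses of Proposition~\ref{prop_torus} pass to $\bar\cM$ and $\bar K=KC/C$. The group $C/(C\cap K)$ acts smoothly, freely and properly on $N/K$, so $\bar K$ is regular. Let $\bar E$ be a factor of $T\bar\cM$. Its pullback $E$ is a subquotient of $T\cM$. The group $\G\cap C$ is dense in $C$ and acts trivially on $\bar E$, so every subcocycle of $E$ is a pullback. Hence $E$ is irreducible, and therefore flat along $K$. The slow projection of $E$ is the pullback of that of $\bar E$. It follows that $\bar E$ is flat along $\bar K$.

The smallest rational normal subgroup containing $\bar K$ is $N_*/C$. We repeat the construction until the image of $K$ is trivial. At that stage we have divided by a rational normal subgroup lying between $K$ and $N_*$, that is, by $N_*$. Thus $f$ is an iterated torus extension of an expanding map of $\Gamma N_*\backslash N$, and so is $g$. A function on this base is smooth if and only if its pullback to $N$ is smooth. The pullback factors through $N/K$, so it is smooth for $\cM$ if and only if it is smooth for $\cM'$. Hence the two bases carry the same smooth structure.

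Conversely, suppose that $f$ and $g$ have the stated form, and let $B_1,\dots,B_l$ be the torus endomorphisms in the tower of $f$. At a point $p=f^n(p)$, the eigenvalues of $Df^n$ are those of $D\bar f^n$ together with those of the $B_i^n$. The fundamental group of the fiber through $p$ has an invariant central series on whose quotients $f^n$ acts by the $B_i^n$. So the latter eigenvalues are those of $f^n_*$ on the Malcev Lie algebra of this group. They are preserved by $h$, which maps fibers to fibers.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB} and Corollary~\ref{corC}]
One direction of Theorem~\ref{thmB} is Lemma~\ref{lem_dll}. For the other, let $\cM\ne\cM'$ be isospectral. Then $K\ne\{o\}$, and we obtain subgroups $C$ and $C'$ acting smoothly on $\cM$ and $\cM'$ respectively. If $C\ne N$, then $f$ is a torus extension over a base of positive dimension. If $C=N$, then $\cM$ is the Lie group structure, and so $C'\ne N$. In that case $C'$ also acts smoothly on $\cM$, and the same conclusion holds.

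In case (1) of the corollary, a torus extension over a base of positive dimension would give a proper nonzero invariant subspace $H_1(T,\mathbb Q)\subset H_1(M,\mathbb Q)$. In case (2), lift $f$, $g$ and $h$ to finite covers with nilpotent fundamental group. Some point over $p$ is periodic, and none of its eigenvalues is an algebraic integer. But in a torus extension every periodic point has the eigenvalues of a power of $B$ among its eigenvalues.
\end{proof}

\section{The proof}\label{sec_proof}

Sections~\ref{sec_trace}--\ref{sec_flat} prove Proposition~\ref{prop_flat}. Sections~\ref{sec_flow} and~\ref{sec_torus} prove Proposition~\ref{prop_torus}.

\subsection{Asymptotic formula for traces along shadowing periodic orbits}\label{sec_trace}

Fix $\gamma_1,\dots,\gamma_k\in\G$ and integers $m_1,\dots,m_k\ge0$, and put
$$
a_n=\gamma_1L^{-n-m_1}\cdots\gamma_kL^{-n-m_k}.
$$
The corresponding periodic orbit makes $k$ homoclinic excursions, separated by about $n$ iterates near the fixed point.

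\begin{lemma}\label{lem_trace}
For every cocycle $E\ne0$ there is $\theta<1$ such that
$$
\chi_E(a_n)=\tr\big(R_{\gamma_1}\Lambda^{n+m_1}\cdots R_{\gamma_k}\Lambda^{n+m_k}\big)+O\big((\theta\rho^k)^n\big).
$$
\end{lemma}

\begin{proof}
For large $n$, the map $a_n$ sends a small ball around $\gamma_1o$ into itself, so $x_{a_n}$ lies in that ball. Apply the factors of $a_n$ to $x_{a_n}$ one at a time. Each power of $L^{-1}$ is applied at a point of a fixed compact set, and each $\gamma_i$ is applied at a point which is $O(\kappa^n)$-close to $o$. Substitute~\eqref{eq_slow} for the powers of $L^{-1}$. After a cyclic permutation inside the trace, each $\gamma_i$ appears between $\sigma$ and the inclusion of $U$. There it equals $R_{\gamma_i}+O(\kappa^n)$. Since $\|\Lambda^n\|=O((\rho e^\eps)^n)$ for all $\eps>0$, the formula follows.
\end{proof}

We will twice use the following elementary fact. If a finite sum $\sum_\nu p_\nu(n)\nu^n$, with polynomial coefficients and all $|\nu|\ge\delta$, is $O(\delta_1^n)$ for some $\delta_1<\delta$, then it vanishes identically.

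Let $E$ and $E'$ be as in Proposition~\ref{prop_flat}. Choose composition series, the first of which passes through a given factor of $E$. Replacing each cocycle by the direct sum of its factors $E_i$, respectively $E'_j$, does not change the characters. Let $\rho$ be the largest of the numbers $\rho(E_i)$ and $\rho(E'_j)$, and form the modules
$$
\bigoplus_{\rho(E_i)=\rho}U(E_i),\qquad\bigoplus_{\rho(E'_j)=\rho}U(E'_j).
$$
By Lemma~\ref{lem_trace} and the fact above, the word $R_{\gamma_1}\Lambda^{n+m_1}\cdots R_{\gamma_k}\Lambda^{n+m_k}$ has the same trace on both modules for all $n\geq0$. Taking $n=0$ and noting that $R_o=\id$, we see that all words have the same traces. Both modules are semisimple by Lemma~\ref{lem_irr}. In characteristic zero, finite-dimensional semisimple modules with equal traces are isomorphic~\cite[Ch.~XVII, \S3]{La}. Hence $U(E_i)\cong U(E'_j)$ for some $i$ and $j$.

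We will prove the following statement.

\begin{lemma}\label{lem_pair}
Let $E$ and $E'$ be irreducible cocycles over $\cM$ and $\cM'$ whose modules $U(E)$ and $U(E')$ are isomorphic. Then $E$ and $E'$ are flat along $K$, and they are continuously isomorphic. The isomorphism is smooth if $\cM=\cM'$.
\end{lemma}

In particular $\chi_{E_i}=\chi_{E'_j}$. We remove these two factors and repeat the argument until none are left. So Proposition~\ref{prop_flat} follows from Lemma~\ref{lem_pair}.

Until the end of Section~\ref{sec_flat}, $E$ and $E'$ are as in Lemma~\ref{lem_pair}, and we identify $U(E)=U(E')=U$. Then $\iota$ and $\iota'$ take values in the same space $\cF$, and they agree on $U$.

\subsection{Comparing jets in the two smooth structures}

For a section $\tau$ of $E^*$, put $P\tau=\tau\circ L^{-1}$. A smooth section is \emph{homogeneous of weight $t$} if it lies in a finite-dimensional $P$-invariant space on which all eigenvalues of $P$ have modulus $t$. It is \emph{finite} if it is a finite sum of homogeneous sections. The same terms apply to functions, which are sections of the trivial line bundle. The next lemma is a form of Sternberg's normal form theorem~\cite{St}. It holds for any cocycle.

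\begin{lemma}\label{lem_nf}
For every $\delta>0$ there is a linear projection $\tau\mapsto\tau_\delta$ from the smooth sections of $E^*$ onto the span of the homogeneous sections of weight at least $\delta$, with the following properties.
\begin{enumerate}
\item For some $\delta_1<\delta$, we have $P^n(\tau-\tau_\delta)=O(\delta_1^n)$ in $C^k$ on compact sets, for every $k$.
\item The section $\tau_\delta$ depends only on the jet of $\tau$ at $o$ of some order $r(\delta)$.
\item Given $s$, if $\delta$ is small enough, then $\tau$ and $\tau_\delta$ have the same $s$-jet at $o$ for all $\tau$.
\end{enumerate}
Moreover, near $o$ there are a chart of $\cM$ and a frame of $E^*$ in which all finite sections are polynomial.
\end{lemma}

\begin{proof}
Choose $r$ with $\kappa^{r+1}\rho<\delta$. Let $P$ act on the bounded $C^k$ sections over a ball centered at $o$, where $k>r$. By~\eqref{eq_flat} and~\eqref{eq_growth}, its spectral radius on the sections with zero $r$-jet at $o$ is at most $\kappa^{r+1}\rho$. This subspace has finite codimension. Hence the spectral subspace for $\{|z|\ge\delta\}$ is finite-dimensional and maps isomorphically onto the corresponding spectral subspace of $r$-jets. It therefore does not depend on $k$ or on the ball, and it consists of global smooth sections. The spectral projection satisfies (1) and (2). Since $P$ is invertible on $s$-jets, (3) follows from (1).

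By (3) we can choose a frame of homogeneous sections and a chart of homogeneous functions near $o$. A monomial in the chart times an element of the frame is homogeneous. Let $\tau$ be finite, so that $\tau=\tau_\delta$ for small $\delta$. Let $p$ be a linear combination of such monomials with the same $r(\delta)$-jet as $\tau$. Then $\tau=p_\delta$, and $p_\delta$ is obtained from $p$ by deleting some terms.
\end{proof}

Let $\cS$ be the space of pairs $(\tau,\tau')$ of smooth sections of $E^*$ and $E'^*$ such that
$$
\tau(\gamma u)=\tau'(\gamma u)\qquad\text{for all }\gamma\in\G,\ u\in U.
$$
This space is $\cG$-invariant. It contains the pairs $(\xi\circ\sigma\circ\gamma,\ \xi\circ\sigma'\circ\gamma)$, $\xi\in U^*$, which are the coordinates of $\iota$ and $\iota'$. By Lemma~\ref{lem_irr}, $\tau=0$ if and only if $\tau'=0$. Let $\cB\subset\cS$ be the $L$-invariant subspace of pairs of finite sections. We write $j^r_x$ for the $r$-jet at $x$, taken in $\cM$ for $\tau$ and in $\cM'$ for $\tau'$. We write $j^r_{V,x}\tau$ for the $r$-jet at $x$ of the restriction of $\tau$ to the leaf $xK$.

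\begin{lemma}\label{lem_jets}
\begin{enumerate}
\item Each of the linear maps which send $(\tau,\tau')$ to
$$
j^r_x\tau,\qquad j^s_x\tau',\qquad(j^r_x\tau,j^s_x\tau'),\qquad j^r_{V,x}\tau
$$
has the same rank on $\cB$ as on $\cS$, and this rank does not depend on $x$.
\item For every $s$ there is $r$ such that, for all $x\in N$ and $(\tau,\tau')\in\cS$,
$$
j^r_x\tau=0\ \Rightarrow\ j^s_x\tau'=0,\qquad j^r_x\tau'=0\ \Rightarrow\ j^s_x\tau=0.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\tau,\tau')\in\cS$. The sequence $\tau_\delta(L^{-n}\gamma u)-\tau'_\delta(L^{-n}\gamma u)$ is an exponential polynomial with all moduli at least $\delta$. By Lemma~\ref{lem_nf}(1) it is $O(\delta_1^n)$ for some $\delta_1<\delta$, so it vanishes. Thus $(\tau_\delta,\tau'_\delta)\in\cB$. By Lemma~\ref{lem_nf}(3), the ranks on $\cB$ and on $\cS$ agree at $o$.

The rank on $\cS$ is constant by~\ref{H}. The rank on $\cB$ is lower semicontinuous and $L$-invariant, and $L^{-n}x\to o$. So it is everywhere at least its value at $o$. As $\cB\subset\cS$, this proves (1).

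Given $s$, choose $\delta$ as in Lemma~\ref{lem_nf}(3) for $E'$, and put $r=r(\delta)$. If $j^r_o\tau=0$, then $\tau_\delta=0$. Hence $\tau'_\delta=0$, and so $j^s_o\tau'=0$. This implication is an equality between two of the ranks in (1), so it holds at every point. The second implication is symmetric.
\end{proof}

\subsection{Finite dimensionality along the leaves}

For $x\in N$ put
$$
\hat E_x=\sum_{k\in K}\iota(E_{xk})\subset\cF .
$$

\begin{lemma}\label{lem_fd}
The spaces $\hat E_x$ are finite-dimensional and form a smooth bundle over $N/K$.
\end{lemma}

\begin{proof}
\emph{Step 1: an analytic hull of the diagonal.}
The charts of Lemma~\ref{lem_nf} for $\cM$ and $\cM'$ define a real analytic structure on a neighborhood of $(o,o)$ in $\cM\times\cM'$. Among the connected embedded analytic submanifolds of this neighborhood which contain a nonempty open piece $\Delta$ of the diagonal, choose one, $Z$, of minimal dimension. We may shrink $Z$ around any point of $\Delta$, and we assume that it lies in one analytic chart.

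An analytic function $\Phi$ on $Z$ which vanishes on $\Delta$ is zero. Otherwise some derivative of $\Phi$ would vanish on $\Delta$ and have nonzero differential at a point of $\Delta$. Near that point its zero set would contradict the minimality of $Z$.

Let $p\colon Z\to\cM$ and $p'\colon Z\to\cM'$ be the projections. Their images have interior, so by Sard's theorem each has full rank somewhere. By the previous paragraph, applied to minors, each has full rank at some point of $\Delta$. Shrinking $Z$ twice, we make both of them submersions. In the same way we arrange that the Lie algebra generated by analytic frames of $\ker dp$ and $\ker dp'$ has constant rank. It then defines a foliation $\mathcal W$ of $Z$.

Fix $(x_0,x_0)\in\Delta$. Near this point, a first integral of $\mathcal W$ has the form $\phi\circ p=\phi'\circ p'$ with $\phi$ and $\phi'$ smooth. Restricting to the diagonal gives $\phi=\phi'$, so $\phi$ is matching. By Lemma~\ref{lem_K}, the image under $p$ of the local leaf of $\mathcal W$ through $(x_0,x_0)$ contains a neighborhood of $x_0$ in $x_0K$.

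By Chow's theorem~\cite{Ch}, there is $m$ such that every point of this leaf close to $(x_0,x_0)$ is joined to $(x_0,x_0)$ by a chain of at most $m$ arcs, each lying in a fiber of $p$ or of $p'$.

\emph{Step 2: propagation along chains.}
Let $s$ and $r$ be as in Lemma~\ref{lem_jets}(2). Let $d_r$ be the rank of $(\tau,\tau')\mapsto j^r_x\tau$ on $\cB$, which does not depend on $x$. For $(x,y)\in Z$, consider the map
$$
\cB\ni(\tau,\tau')\mapsto(j^r_x\tau,\ j^s_y\tau').
$$
Its minors are analytic on $Z$, because finite sections are polynomial. Its rank equals $d_r$ on $\Delta$, so it is at most $d_r$ on all of $Z$. Its first component already has rank $d_r$. Together with the symmetric argument, this shows that for all $(x,y)\in Z$ and $(\tau,\tau')\in\cB$,
$$
j^r_x\tau=0\ \Rightarrow\ j^s_y\tau'=0,\qquad j^r_y\tau'=0\ \Rightarrow\ j^s_x\tau=0 .
$$
Along each arc of a chain, one of the two coordinates $x$, $y$ is fixed. So we can apply these implications successively along a chain, at most $m+1$ times. We obtain an integer $r_*$ with the following property: if $(\tau,\tau')\in\cB$ and $j^{r_*}_{x_0}\tau=0$, then $\tau$ vanishes on a neighborhood of $x_0$ in $x_0K$.

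\emph{Step 3: conclusion.}
Let $c_s$ be the rank of $(\tau,\tau')\mapsto j^s_{V,x}\tau$. By Lemma~\ref{lem_jets}(1), it is the same on $\cB$ and on $\cS$, and at all points. By Step~2, $c_s\le d_{r_*}$ for all $s$. Choose $s$ with $c_s=c_{s+1}$. Then, on $\cS$, the jet $j^{s+1}_{V,x}\tau$ is a linear function of $j^s_{V,x}\tau$ which depends smoothly on $x$. Hence $j^s_V\tau$ solves a fixed linear differential equation along each smooth path in a leaf. So the restriction of $\tau$ to a leaf is determined by its $s$-jet at one point.

In particular, the coordinates of $\iota$ span a finite-dimensional space on each leaf. This means that $\dim\hat E_x<\infty$. The dimension is constant by~\ref{H}. Smooth local frames are obtained by applying $\iota$ to smooth vectors over local sections of $\cM\to N/K$.
\end{proof}

\subsection{Flatness}\label{sec_flat}

We now finish the proof of Lemma~\ref{lem_pair}. Identify $E_x$ with $\iota(E_x)\subset\hat E_x$. For $x,y\in N$ put
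$$
\cH(x,y)=\{\alpha\in\mathrm{Hom}(\hat E_x,\hat E_y):\ \alpha(E_{xk})\subset E_{yk}\ \text{for all }k\in K\}.
$$
The dimension of $\cH(x,y)$ is upper semicontinuous and invariant under $\G\times\G$, hence constant. So, locally, $\cH$ is cut out by finitely many of the defining conditions. As right translations are H\"older, $\cH$ is a locally H\"older vector bundle over $N\times N$. It is invariant under the diagonal action of $\cG$.

The space $\cH_x=\cH(x,x)$ is the algebra of endomorphisms of $\hat E_x$ which preserve $E_y$ for all $y\in xK$. It depends only on the leaf. It depends smoothly on $x$, since these conditions can be written using local sections of $\cM\to N/K$.

We claim that the form $\tr(\alpha\beta)$ is nondegenerate on $\cH_x$. Its kernel $\mathcal N_x$ is a nilpotent ideal, because all powers of its elements have zero trace. By~\ref{H}, the spaces $\mathcal N_x$ form a smooth bundle, and the spaces $\mathcal N_xE_x$ form a subcocycle of $E$. This subcocycle is proper by nilpotency, so it is zero. Thus $\mathcal N_x$ annihilates $E_y$ for all $y\in xK$, and $\mathcal N_x=0$.

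Now let $y\in xK$, so that $\hat E_y=\hat E_x$. The pairing $\tr(\alpha\beta)$ between $\cH(x,y)$ and $\cH_x$ is nondegenerate for $(x,y)$ near $(o,o)$, by continuity. By $L$-invariance it is nondegenerate for all such pairs. So there is a unique $\alpha_{x,y}\in\cH(x,y)$ with
$$
\tr(\alpha_{x,y}\beta)=\tr\beta\qquad\text{for all }\beta\in\cH_x .
$$
This family is $\cG$-equivariant and locally H\"older, and $\alpha_{o,o}=\id$.

Let $\hat\sigma\colon\cF\to U$ be evaluation at the identity of $\G$. It satisfies $\hat\sigma\circ L^{-1}=\Lambda\hat\sigma$. A vector $w\in\hat E_x$ is a finite sum of vectors of $E$, so $\|L^{-n}w\|=O((\rho e^\eps)^n)$ by~\eqref{eq_growth}. If $\eta>0$ is a H\"older exponent of $\alpha$ near $(o,o)$, we get
$$
\hat\sigma(\alpha_{x,y}w-w)=\Lambda^{-n}\hat\sigma\big((\alpha_{L^{-n}x,L^{-n}y}-\id)L^{-n}w\big)=O\big((e^{2\eps}\kappa^\eta)^n\big).
$$
For small $\eps$ the right side tends to zero, so the left side vanishes. Applying this to $\gamma x$, $\gamma y$ and $\gamma w$ shows that the function $\alpha_{x,y}w-w\in\cF$ vanishes at every $\gamma\in\G$. Hence $\alpha_{x,y}=\id$, and so $E_x=E_y$. Thus $E$ is flat along $K$, and by symmetry so is $E'$.

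The families $\iota(E_x)$ and $\iota'(E'_x)$ are now smooth bundles over $N/K$, where the two smooth structures agree. Their intersection has constant dimension by~\ref{H}, and it contains $\iota(U)$ at $o$. It therefore defines a nonzero subcocycle of both $E$ and $E'$. By irreducibility, $\iota(E_x)=\iota'(E'_x)$ for all $x$, and $\iota'^{-1}\circ\iota$ is the required isomorphism. This proves Lemma~\ref{lem_pair} and Proposition~\ref{prop_flat}.\qed

\subsection{From flatness to a smooth translation flow}\label{sec_flow}

We turn to Proposition~\ref{prop_torus} and assume its hypotheses. Let $M=\Gamma\backslash\cM$, and let $f$ be the induced expanding map.

\begin{lemma}\label{lem_flow}
There is a nonzero finite-dimensional $L$-invariant space $\mathfrak e$ of smooth $\G$-invariant vector fields on $\cM$ with the following properties. The flow of each $X\in\mathfrak e$ is $x\mapsto x\exp(tY)$ for some $Y\in\mathrm{Lie}(K)$, and $L_*^{-n}X\to0$ in $C^\infty(M)$.
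\end{lemma}

\begin{proof}
Let $E$ be an irreducible subcocycle of $TV$. It is flat along $K$, so each $w\in E_x$ extends to a parallel vector field on the leaf $xK$. Let $\Exp(w)$ be the image of $x$ under the time-one map of this field. This construction is $\cG$-equivariant. Near the zero vector of $E_o$, the map $\Exp$ is defined, smooth and injective on fibers. Since $L^{-n}w\to0$ for all $w$, the same holds on all of $E$. Put
$$
\Theta_x(w)=x^{-1}\Exp(w),\qquad w\in E_x.
$$
Then $\Theta$ is continuous and injective on fibers. It satisfies $\Theta_x(0)=o$, $\Theta(\gamma w)=\Theta(w)$ and $\Theta(Lw)=L\Theta(w)$.

Let $x_j\to x$, and let $A_j\colon E_o\to E_{x_j}$ be linear maps with $\Theta_{x_j}\circ A_j=\Theta_o$. The $A_j$ are bounded. Otherwise there would be $w_j\to0$ with $\|A_jw_j\|=1$, and a limit of $A_jw_j$ would be a unit vector $w\in E_x$ with $\Theta_x(w)=o$. Every limit $A$ of the $A_j$ satisfies $\Theta_x\circ A=\Theta_o$, and this equation determines $A$.

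Apply this first to $A_j=\gamma_j|_{E_o}$, with $\gamma_j\in\G$ tending to $x$. It shows that $A_x=\Theta_x^{-1}\circ\Theta_o$ is a well-defined linear isomorphism for every $x$. A second application shows that $A_x$ is continuous in $x$. We have $A_{\gamma x}=\gamma A_x$ and $A_{Lx}L=LA_x$. So $E$ has the same character as the constant cocycle $N\times E_o$, where $\G$ acts trivially on $E_o$. All factors of a constant cocycle are constant, because $\G$ is dense. By Proposition~\ref{prop_flat} with $\cM'=\cM$, the cocycle $E$ is smoothly isomorphic to a constant one.

Let $\mathfrak e$ be the resulting space of constant sections of $E\subset TV$. These vector fields descend to $M$, so they are complete. Their flows commute with $\G$, hence with all left translations. They are therefore right translations by one-parameter subgroups of $K$. Finally, evaluation at $o$ embeds $\mathfrak e$ equivariantly in $T_o\cM$, so $L_*^{-1}$ is a contraction of the finite-dimensional space $\mathfrak e$.
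\end{proof}

\subsection{From a flow to a smooth torus action}\label{sec_torus}

Let $(\hat M,\hat f)$ be the natural extension of $f$. Its points are the backward orbits $\omega=(x_0,x_{-1},\dots)$. It carries the $\hat f$-invariant probability measure induced by Haar measure on $\Gamma\backslash N$. The group $N$ acts on $\hat M$ on the right, preserving this measure, by
$$
(\omega a)_{-n}=x_{-n}L^{-n}(a),\qquad\text{and}\qquad\hat f(\omega a)=\hat f(\omega)L(a).
$$

Given $\omega$, pull back the smooth structure and the metric of $M$ by the coverings $N\to M$, $a\mapsto x_{-n}L^{-n}(a)$. We obtain one smooth structure $\cM_\omega$ on $N$, which is a left translate of $\cM$, and a sequence of metrics $\mathsf g_n$ with $\mathsf g_{n+1}\le\kappa^2\mathsf g_n$. Let $\|\phi\|_{k,n}$ be the $C^k$ norm of $\phi$, with respect to $\mathsf g_n$, on the unit $\mathsf g_n$-ball centered at $o$. Fix $b>\log\sup\|Df\|$ and put
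$$
\cP_\omega=\Big\{\phi\in C^\infty(\cM_\omega):\ \limsup_{n\to\infty}\frac1n\log\|\phi\|_{k,n}\le b\ \text{ for all }k\Big\}.
$$
Because the metrics shrink, this space does not change if we alter the radius or the center of the balls. Consequently
\begin{equation}\label{eq_equiv}
\cP_{\omega a}=\{\phi(a\,\cdot):\phi\in\cP_\omega\},\qquad\cP_{\hat f\omega}=\{\phi\circ L^{-1}:\phi\in\cP_\omega\}.
\end{equation}
Moreover, $\cP_\omega$ is invariant under the right translations $\exp(tY)$ of Lemma~\ref{lem_flow}. Indeed, in the $n$-th covering such a translation is the flow of $L_*^{-n}X$, and these flows are bounded in $C^\infty$.

\begin{lemma}\label{lem_poly}
The spaces $\cP_\omega$ depend measurably on $\omega$, and their dimensions are bounded by a constant $d_0$. For almost every $\omega$, the space $\cP_\omega$ contains a system of local coordinates of $\cM_\omega$ at $o$.
\end{lemma}

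\begin{proof}
Choose $r$ with $\kappa^{r+1}e^b<1$. By~\eqref{eq_flat}, if $\psi$ has zero $r$-jet at $o$, then for $k>r$ and $m\le n$,
\begin{equation}\label{eq_flat2}
\|\psi\|_{k,m}\le c_k\,\kappa^{(r+1)(n-m)}\|\psi\|_{k,n}.
\end{equation}
Letting $n\to\infty$, we see that an element of $\cP_\omega$ is determined by its $r$-jet at $o$. This bounds the dimension.

Let $J_\omega$ be the space of $r$-jets $j$ at $o$ whose $\mathsf g_n$-norms $|j|_n$ grow with exponent at most $b$. Given $j\in J_\omega$, let $p_n$ be the polynomial of degree at most $r$ in $\mathsf g_n$-normal coordinates with jet $j$, multiplied by a fixed cutoff function. Then $p_{n+1}-p_n$ has zero $r$-jet, and
$$
\|p_n\|_{k,n}+\|p_{n+1}-p_n\|_{k,n}=O(e^{(b+\eps)n})
$$
for every $\eps>0$. By~\eqref{eq_flat2}, the functions $p_n$ converge to a smooth function $\phi$ with $\|\phi\|_{k,m}=O(e^{(b+\eps)m})$. Hence $\cP_\omega\cong J_\omega$, and this isomorphism is measurable in $\omega$.

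Apply Oseledets' theorem to the cocycle $j\mapsto j\circ f$ on $r$-jets, over the invertible map $\hat f^{-1}$. Almost everywhere, $J_\omega$ is the sum of the Oseledets spaces with exponents at most $b$. The projection to $1$-jets is equivariant and onto, so it maps the Oseledets splitting onto the Oseledets splitting. All exponents on $1$-jets are less than $b$. Hence $J_\omega$ surjects onto the $1$-jets.
\end{proof}

\begin{lemma}\label{lem_mautner}
Let $\mathcal I\subset L^2(\hat M)$ be the space of functions invariant under all the one-parameter subgroups given by Lemma~\ref{lem_flow}. There is a nontrivial rational $L$-invariant subgroup $C\subset N_*$, central in $N$, which acts trivially on $\mathcal I$.
\end{lemma}

\begin{proof}
Let $\mathfrak s$ be the Lie algebra of the closed subgroup of $N$ which acts trivially on $\mathcal I$. It is $L$-invariant, since $\hat f$ preserves $\mathcal I$. The Lie algebra $\mathfrak n_*$ of $N_*$ is also $L$-invariant, and $\mathfrak s\cap\mathfrak n_*\ne0$.

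We use Mautner's argument (see~\cite{Mo}). Suppose that $Y\in\mathfrak s\cap\mathfrak n_*$ is not central. Choose $Y_1\in\mathfrak n$ and $m\ge1$ with $\ad_Y^mY_1\ne0=\ad_Y^{m+1}Y_1$. For $c\in\R$ and $t\to\infty$,
$$
\exp(tY)\exp(ct^{-m}Y_1)\exp(-tY)\longrightarrow\exp\Big(\frac c{m!}\ad_Y^mY_1\Big).
$$
The left side moves a vector of $\mathcal I$ by the same distance as $\exp(ct^{-m}Y_1)$ does, and this distance tends to zero. So $\ad_Y^mY_1\in\mathfrak s\cap\mathfrak n_*$. This element lies deeper in the lower central series than $Y$. After finitely many steps we reach a nonzero central element. Thus the intersection $\mathfrak c$ of $\mathfrak s\cap\mathfrak n_*$ with the center of $\mathfrak n$ is nonzero. It is $L$-invariant.

Let $\bar{\mathfrak c}$ be the smallest rational subspace containing $\mathfrak c$. It is central and lies in $\mathfrak n_*$. Conditional expectation onto the coordinate $x_{-n}$ commutes with the action of $N$, and the center of $N$ acts on this coordinate through a compact torus. So the conditional expectations of any element of $\mathcal I$ are invariant under $\exp\bar{\mathfrak c}$. By martingale convergence, $\bar{\mathfrak c}\subset\mathfrak s$. Therefore $\mathfrak c=\bar{\mathfrak c}$, and we take $C=\exp\mathfrak c$.
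\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop_torus}]
Let $W(\omega)$ be the space of restrictions to $C$ of the functions in $\cP_\omega$. Let $a=\exp(tY)$ be as in Lemma~\ref{lem_flow}. We have $az=za$ for $z\in C$, and $\cP_\omega$ is invariant under right translation by $a$. So~\eqref{eq_equiv} gives $W(\omega a)=W(\omega)$.

The space $W(\omega)$ is encoded by countably many bounded measurable functions of $\omega$. One can take the entries of the orthogonal projections onto its images under evaluation at finite subsets of a countable dense subset of $C$. These functions belong to $\mathcal I$. By Lemma~\ref{lem_mautner}, for each $z\in C$ we have $W(\omega z)=W(\omega)$ almost everywhere. But $W(\omega z)$ is the translate of $W(\omega)$ by $z$. Using a countable dense set of $z$, we conclude that for almost every $\omega$ the space $W(\omega)$ is translation invariant.

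A finite-dimensional translation invariant space of continuous functions on the vector group $C$ consists of exponential polynomials. By~\eqref{eq_equiv}, passing from $\omega$ to $\hat f\omega$ composes their frequencies with the contraction $L^{-1}$. By Poincar\'e recurrence, almost surely all frequencies are zero. So $W(\omega)$ consists of polynomials. Being translation invariant of dimension at most $d_0$, it consists of polynomials of degree less than $d_0$.

By Fubini's theorem, we can choose $\omega$ such that this holds at $\omega a$ for almost every $a\in N$, and such that $\cP_\omega$ contains local coordinates at $o$. Let $\phi\in\cP_\omega$. The function $z\mapsto\phi(az)$ is a polynomial of degree less than $d_0$ for almost every $a$, hence for every $a$ by continuity. Since $\G\cap C$ is dense in $C$, it contains interpolation nodes $z_1,\dots,z_l$ for such polynomials. Thus, for certain polynomials $\ell_i$,
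$$
\phi(az)=\sum_{i=1}^l\ell_i(z)\,\phi(z_ia)\qquad\text{for all }a\in N,\ z\in C.
$$
Translation by the central element $z_i\in\G$ is smooth on $\cM_\omega$. Hence $(a,z)\mapsto\phi(az)$ is smooth on $\cM_\omega\times C$. Letting $\phi$ run through local coordinates, we see that the action of $C$ on $\cM_\omega$ is smooth near $(o,o)$.

Since $\cM_\omega$ is a left translate of $\cM$ and $C$ is central, the action $\cM\times C\to\cM$ is smooth near some point $(x,o)$. It commutes with $\G$, whose orbits are dense, so it is smooth near $\cM\times\{o\}$. By the group law it is smooth everywhere. This completes the proof of Proposition~\ref{prop_torus}, and with it the proofs of Theorems~\ref{thmA} and~\ref{thmB}.
\end{proof}

\end{document}
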